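\documentclass[12pt, reqno]{amsart}

\usepackage{amssymb, amsmath, amsthm, enumerate}
\usepackage[colorlinks=true]{hyperref}
\usepackage{fullpage}

\newtheorem{lemma}{Lemma}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{rmk}[lemma]{Remark}

\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calS}{{\mathcal S}}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hom}{Hom}

\title{Zero-cycles on the real components of rationally connected varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A conjecture of Colliot-Th\'el\`ene, Sansuc, Kato and Saito predicts which local $0$-cycles on a variety over a number field come from global ones. For every smooth projective rationally connected variety, we prove the prediction for degree $0$ cycles at a real place that are orthogonal to the local Brauer group. This settles the archimedean case of weak approximation for degree $0$ cycles on all smooth Fano complete intersections of dimension at least $3$. The result is unconditional and requires no fibration or group action on the variety.
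\end{abstract}

\maketitle

For a smooth projective variety $X$, let $A_0(X)$ be the group of $0$-cycles of degree $0$ modulo rational equivalence. Suppose that $X$ is defined over a number field $k$ and is (geometrically) rationally connected. Then $A_0(X_{k_v})$ vanishes for almost all places $v$~\cite{KSz}, and a conjecture of Colliot-Th\'el\`ene, Sansuc, Kato and Saito~\cite{CTS, KS, CT95} asserts that the complex
\begin{equation}\label{eq:E}
 A_0(X)\longrightarrow \bigoplus_v A_0(X_{k_v})\longrightarrow \Hom(\Br(X),\Q/\Z)
\end{equation}
is exact. At a real place, the class of a cycle records the parity of its number of real points on each connected component of $X(k_v)$. So the conjecture predicts, for instance, that if a smooth quartic threefold over $\Q$ has disconnected real locus, then each component contains an odd number of the conjugates of some algebraic point. Every component contains many algebraic points, and the difficulty lies in controlling the parity. The cycles cut out by a family of lines, say, all have the same parities.

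We prove this prediction, along with its analogue for every rationally connected variety.

\begin{thm}\label{thm:Intro}
Let $X$ be a smooth projective rationally connected variety over a number field $k$, and let $v$ be a real place. Suppose that $\xi_v\in A_0(X_{k_v})$ is orthogonal to $\Br(X_{k_v})$. Then there is a class in $A_0(X)$ whose image is $\xi_v$ at $v$ and $0$ at every other place.
\end{thm}

The hypothesis is automatic for Fano complete intersections of dimension at least $3$, so on these all parities at all real places occur (Corollary~\ref{cor:CI}).

Salberger~\cite{Sal} proved that~\eqref{eq:E} is exact for conic bundles over $\PP^1$. His method was extended by Colliot-Th\'el\`ene and Swinnerton-Dyer~\cite{CTSD}, among others, and led to the theorems of Harpaz and Wittenberg on fibrations~\cite{HW16} and homogeneous spaces~\cite{HW20}. By work of Liang~\cite{Liang}, exactness also follows from the corresponding statement for rational points over all finite extensions of $k$. That statement is known for complete intersections of very large dimension~\cite{Skinner} and for intersections of two quadrics in $\PP^n$ with $n\geq 6$ (see~\cite{Wei}). Each of these results depends on special geometry or on having many variables. To our knowledge, the prediction above was open already for quartic threefolds. For recent progress over global function fields, see~\cite{TX}.

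The proof of Theorem~\ref{thm:Intro} occupies Section~\ref{sec:family} and takes place on a parameter space of conics mapping to $X$. A real conic can shrink to a point, lose its real points, and then reappear on a different component of $X(\R)$. We construct paths of conics that do this in Sections~\ref{sec:adding}--\ref{sec:real}. In Section~\ref{sec:global}, we approximate these paths by a curve over $k$ and obtain a pencil of products of conics whose Brauer group does not detect the passage between components. The theorem then follows from~\cite{HW16}. Section~\ref{sec:complements} treats complete intersections and describes which parts of the conjecture remain open.

\section{A family of conics}\label{sec:family}

Fix $X$, $k$ and $v$ as in Theorem~\ref{thm:Intro}, identify $k_v$ with $\R$, and write $\sigma$ for complex conjugation. We will use the following facts.
\begin{enumerate}[(a)]
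 \item\label{it:a} The manifold $X(\CC)$ is simply connected~\cite[Corollary 4.18]{Debarre}, $A_0(X_\CC)=0$, and some positive integer annihilates $A_0(X_K)$ for all field extensions $K/k$~\cite[Proposition 11]{CT05}.
 \item\label{it:b} A class in $\CH_0(X_\R)$ is a norm from $\CH_0(X_\CC)$ if and only if it has an even number of real points on each component of $X(\R)$~\cite{CTI}.
 \item\label{it:c} There is a smooth irreducible complex quasi-projective variety $U$ parameterizing maps $h\colon\PP^1\to X_\CC$, such that $h\mapsto (h(0),h(\infty))$ is a smooth surjection $U\to X_\CC\times X_\CC$ with irreducible fibers (Koll\'ar~\cite{Kol04}).
\end{enumerate}
By~\eqref{it:a} and~\eqref{it:b} there is nothing to prove unless $X(\R)$ has at least two components. We assume this, and fix a point $o\in X(\R)$.

\subsection{The space of conics}

Let $\calC\subset\PP^2\times\A^1$ be the family of conics
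\[
 C_u:\quad X_1^2+X_2^2=uX_0^2.
\]
Over $\CC$ we use the coordinates $z=(X_1+iX_2)/X_0$ and $w=(X_1-iX_2)/X_0$. Then $C_u$ consists of the curve $zw=u$ and the two points $z=\infty$ and $w=\infty$, and $\sigma(z,w)=(\bar w,\bar z)$. The conic $C_0$ is the union of the $z$-line and the $w$-line, and its node is its only real point.

Let $W$ be the $k$-scheme of pairs $(u,f)$, where $f\colon C_u\to X$ satisfies $H^1(C_u,f^*T_X)=0$. It is a disjoint union of quasi-projective varieties, and $u\colon W\to\A^1$ is smooth~\cite[Theorem II.1.7]{Kol96}. Let $W_0$ be the smooth divisor $u=0$.

\subsection{Adding very free curves}\label{sec:adding}

In this subsection we work over $\CC$. Recall that $f\colon\PP^1\to X$ is \emph{very free} if $f^*T_X$ is ample or, equivalently, if sections of $f^*T_X$ can be prescribed at two distinct points. A \emph{type} is an irreducible component of the scheme of very free maps. A \emph{tree} is a stable map of genus $0$ whose components are all very free. Trees form a smooth open substack of the stack of stable maps, and their nodes can be smoothed independently, even with the image of one point held fixed (see~\cite[II.7]{Kol96} and~\cite{FP}). The smoothings of a tree therefore have a well-defined type, which is locally constant in families. We call it the type of the tree.

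For any type $A$, evaluation at $0$ is a smooth map $A\to X$. We say that $A$ is \emph{good} if its general fiber is irreducible. If $B$ is good and $A$ is arbitrary, then $A\times_XB$ is irreducible. Hence all trees $f\cup g$ with $f\in A$ and $g\in B$ have the same type, which we denote by $A+B$. The members of $U$ are very free; let $G$ be their type.

\begin{lemma}\label{lem:types}
The type $G$ is good. Moreover, writing $A^\sharp:=A+G$, we have the following.
\begin{enumerate}[(i)]
 \item\label{it:good} Each $A^\sharp$ is good and contains a curve through any given point of $X$.
 \item\label{it:semi} The types of the form $A^\sharp$ form a commutative semigroup $\calS$, and $A+T^\sharp=A^\sharp+T$ for every type $A$ and every $T\in\calS$.
 \item\label{it:tree} If a tree $f\cup g$ with $f\in A$ and $g\in B$ has type $E$, then $E^{\sharp\sharp}=A^\sharp+B^\sharp$.
\end{enumerate}
\end{lemma}

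\begin{proof}
The stack of trees of type $E$ with a marked smooth point is smooth and irreducible, so its generic fiber over $X$ is smooth and connected. This fiber is geometrically connected as soon as it receives a map from a geometrically connected $\CC(X)$-variety. Thus $E$ is good if some family of marked trees of type $E$ dominates $X$ with irreducible general fiber. For $G$ we take the family $U$. For $A^\sharp$ we take the pairs $(f,h)\in A\times U$ with $f(0)=h(\infty)$, marked at the point $0$ of $h$. By~\eqref{it:c}, all fibers of this family over $X$ are nonempty and irreducible. This proves~\eqref{it:good}.

If $B$ and $B'$ are good, then
\begin{equation}\label{eq:commute}
 (A+B)+B'=(A+B')+B,
\end{equation}
since both sides are the type of a general curve of $A$ with curves of $B$ and $B'$ attached at two general points. In the situation of~\eqref{it:tree}, attaching a member of $U$ to $g$ shows that $E^\sharp=A+B^\sharp$, and~\eqref{eq:commute} then gives~\eqref{it:tree}. The case $E=A+T$ gives $A+T^\sharp=(A+T)^\sharp=A^\sharp+T$. In particular, $\calS$ is closed under addition. Addition of good types is commutative by definition, and so~\eqref{eq:commute} shows that it is associative on $\calS$.
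\end{proof}

\subsection{Conics over $\CC$}\label{sec:gluing}

We now turn loops of rational curves into conics. Given a loop $z\mapsto h_z$ in $U$, the map $z\mapsto h_z((z/R)^\ell)$ is close to $h_z(0)$ for $|z|<R$ and close to $h_z(\infty)$ for $|z|>R$, provided that $\ell$ is large. We use this to pass from a given loop in $X(\CC)$ to the constant loop at $o$.

This is a form of the grafting of rational curves used by Donaldson~\cite{Donaldson} and Gournay~\cite{Gournay}. Related questions about curves on rationally connected varieties are studied in~\cite{TX, Wu}. We give a complete proof of the version we need. Below, ``equivariant'' refers to complex conjugation.

\begin{lemma}\label{lem:charts}
Let $V$ be a smooth quasi-projective $\R$-scheme.
\begin{enumerate}[(i)]
 \item There are a conjugation-stable Stein open set $\Omega\subset\CC^M$ and an equivariant holomorphic submersion $\Omega\to V(\CC)$ with an equivariant continuous section.
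 \item For any equivariant holomorphic submersion $\pi\colon\Omega\to V(\CC)$ from such an open set, there is an equivariant holomorphic map $L$, from a neighborhood of the graph of $\pi$ to $\Omega$, with $\pi L(p,y)=y$ and $L(p,\pi p)=p$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Jouanolou's device~\cite{Jouanolou}, some torsor $V'\to V$ under a vector bundle is a closed subvariety of $\A^M_\R$. Its fibers are affine spaces, so a partition of unity followed by averaging gives an equivariant continuous section. A splitting over $\R$ of the normal sequence of $V'$ gives an equivariant holomorphic retraction of a neighborhood onto $V'(\CC)$. The neighborhood can be taken to be Stein~\cite[Chapter 3]{Forstneric}, and we intersect it with its conjugate. This proves (i).

For (ii), Cartan's Theorem B gives a holomorphic right inverse $j\colon\pi^*T_V\to\Omega\times\CC^M$ of $d\pi$, which we average with its conjugate. The map $(p,\tau)\mapsto(p,\pi(p+j_p\tau))$ identifies a neighborhood of the zero section of $\pi^*T_V$ with a neighborhood of the graph. Under this identification, set $L=p+j_p\tau$.
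\end{proof}

Applying the lemma to $X_\R$ gives $\pi\colon\Omega\to X(\CC)$ with $\Omega\subset\CC^M$, a section $s$, and a map $L$. Put $q=s(o)$.

Next regard $U$ as an $\R$-scheme, so that its complex points are the curves in $U$ and their conjugates. Part (i) gives an open set $\Omega'\subset\CC^{M'}$ parameterizing curves $h_m\colon\PP^1\to X_\CC$, with $h_{\bar m}(\bar r)=\sigma h_m(r)$. Part (ii), applied to $m\mapsto(h_m(0),h_m(\infty))$, gives a map $\Lambda$. The curve with parameter $\Lambda(m,y,y')$ sends $0$ to $y$ and $\infty$ to $y'$.

Fix an integer $n\geq0$ and a real number $\rho>1$. A \emph{datum} is a tuple
\[
 (u,p,m,m')\in\CC\times\CC[z,w]^M\times\CC[z^{\pm1}]^{M'}\times\CC[w^{\pm1}]^{M'},
\]
with all exponents at most $n$ in absolute value, that satisfies the following conditions:
\begin{itemize}
 \item $|u|<\rho$, and $p$ maps the part of $C_u$ where $|z|,|w|\leq\rho^5$ into $\Omega$;
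 \item $\Lambda(m(z),\pi p(z,w),o)$ is defined on the part of $C_u$ where $\rho\leq|z|\leq\rho^5$;
 \item $\Lambda(m'(w),\pi p(z,w),o)$ is defined on the part of $C_u$ where $\rho\leq|w|\leq\rho^5$.
\end{itemize}
The data form an open subset of a finite dimensional vector space. A datum is \emph{real} if $u\in\R$, $p\circ\sigma=\bar p$ and $m'(\bar z)=\overline{m(z)}$.

\begin{lemma}\label{lem:gluing}
Let $K$ be a compact set of data. There is a continuous map $K\to W(\CC)$, assigning to $(u,p,m,m')$ a tree $f\colon C_u\to X_\CC$, with the following properties.
\begin{enumerate}[(i)]
 \item The points $z=\infty$ and $w=\infty$ are sent to $o$.
 \item If $u=0$, then the node is sent to $\pi p(0,0)$. The restriction of $f$ to the $z$-line depends only on $(p,m)$, and the restriction to the $w$-line depends only on $(p,m')$.
 \item Real data give points of $W(\R)$.
\end{enumerate}
\end{lemma}

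\begin{proof}
Cover $C_u$ by the neck $\{|z|,|w|<\rho^2\}$, the collar $\{\rho<|z|<\rho^5\}$, the cap $\{\rho^4<|z|\leq\infty\}$, and the analogous collar and cap for $w$. Since $|z|>\rho$ implies $|w|<1$, the only overlaps are
\[
 O_0=\{\rho<|z|<\rho^2\},\qquad O_\infty=\{\rho^4<|z|<\rho^5\},
\]
and their analogues $O_0'$ and $O_\infty'$ for $w$.

Consider the Banach space of tuples $e=(e_0,e_\infty,e_0',e_\infty')$ of bounded holomorphic $\CC^M$-valued functions on these four annuli. We write $e_0^{>0}$, $e_0^{\leq0}$, and so on, for the parts of a Laurent series with the indicated exponents. These are bounded operators, with values in the bounded holomorphic functions on the corresponding discs in $\PP^1$.

Let $\ell$ be a positive integer. For small $e$ and small $a,b,c\in\CC^M$, define
\begin{align*}
 P&=p+c+e_0^{>0}(z)+(e_0')^{>0}(w) &&\text{on the neck,}\\
 P_1&=p+c-e_0^{\leq0}(z)+(e_0')^{>0}(w) &&\text{on the $z$-collar,}\\
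 Q_1&=q+a-e_\infty^{\geq0}(z) &&\text{on the $z$-collar,}\\
 Q&=q+a+e_\infty^{<0}(z) &&\text{on the $z$-cap,}\\
 F&=h_{\Lambda(m(z),\pi P_1,\pi Q_1)}\bigl((z/\rho^3)^\ell\bigr) &&\text{on the $z$-collar.}
\end{align*}
Make the symmetric definitions on the $w$-side, with $b$ and $m'$ in place of $a$ and $m$. We have $P=P_1+e_0$ on $O_0$ and $Q=Q_1+e_\infty$ on $O_\infty$. Therefore $\pi P$, $F$ and $\pi Q$ agree on the overlaps if
\begin{equation}\label{eq:fixed}
 e_0=L(P_1,F)-P_1\ \text{ on }O_0,\qquad e_\infty=L(Q_1,F)-Q_1\ \text{ on }O_\infty.
\end{equation}
Write these equations, together with their analogues for $w$, as $e=\Theta(e)$.

Choose $\eta>0$, independent of $\ell$, such that the arguments of $\pi$ and $\Lambda$ stay in fixed compact subsets of their domains whenever the datum is near $K$ and $\|e\|,|a|,|b|,|c|\leq\eta$. The function $(z/\rho^3)^\ell$ has absolute value at most $\rho^{-\ell}$ on $O_0$ and at least $\rho^\ell$ on $O_\infty$. Hence $F$ is within $O(\rho^{-\ell})$ of $\pi P_1$ on $O_0$ and of $\pi Q_1$ on $O_\infty$, uniformly in all the parameters. So for large $\ell$ the map $\Theta$ is defined and holomorphic on $\|e\|<\eta$, and has size $O(\rho^{-\ell})$. By the Cauchy estimates, we can fix $\ell$ so that $\Theta$ is a uniform contraction of the ball $\|e\|\leq\eta/2$.

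The unique fixed point in this ball depends holomorphically on the datum and on $(a,b,c)$. It defines a holomorphic family of maps $C_u\to X_\CC$, which are algebraic by GAGA. They send $z=\infty$ to $\pi(q+a)$ and $w=\infty$ to $\pi(q+b)$. If $u=0$, they send the node to $\pi(p(0,0)+c)$. Varying $a$, $b$ and $c$ thus moves two points of each component independently, so each component is very free.

Let $f$ be the map with $a=b=c=0$. When $u=0$, the term $(e_0')^{>0}(w)$ vanishes on the $z$-line, so~\eqref{eq:fixed} does not involve the $w$-side, and conversely. This gives (ii). For a real datum $\Theta$ commutes with conjugation, so (iii) follows from the uniqueness of the fixed point.
\end{proof}

\subsection{Conics over $\R$}\label{sec:real}

Let $U_o=\{h\in U: h(\infty)=o\}$. By~\eqref{it:c}, evaluation at $0$ is a surjective submersion $U_o(\CC)\to X(\CC)$ with connected fibers. It is a topological fiber bundle outside a proper Zariski closed subset $Z$~\cite[Corollaire 5.1]{Verdier}. We take $Z$ to be $\sigma$-stable, and fix a $\sigma$-stable stratification of $Z$ by smooth subvarieties.

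A \emph{cylinder} from $x$ to $y$, where $x,y\notin Z$, is a smooth map $\Sigma\colon[0,1]\times S^1\to X(\CC)$ that equals $x$ near $\{0\}\times S^1$ and $y$ near $\{1\}\times S^1$. Collapsing the two boundary circles gives a class $[\Sigma]$ in $H_2:=H_2(X(\CC),\Z)=\pi_2(X(\CC))$. A cylinder is \emph{real} if $\Sigma(t,-z)=\sigma\Sigma(t,z)$. It is \emph{flat} if it avoids $Z$ and does not depend on $z\in S^1$.

A \emph{lift} of $\Sigma$ is a continuous map $\mu\colon[0,1]\times S^1\to\Omega'$ with $h_\mu(0)=\Sigma$ and $h_\mu(\infty)=o$. Its \emph{ends} are the loops $\mu(0,\cdot)$ and $\mu(1,\cdot)$, which need not be constant. A flat cylinder has a lift that does not depend on $z$.

\begin{lemma}\label{lem:lifts}
\hfill
\begin{enumerate}[(i)]
 \item A cylinder $\Sigma$ with $\Sigma^{-1}(Z)$ finite has a lift.
 \item Suppose that $\Sigma$ is transverse to the strata of $Z$ and that $[\Sigma]=0$. Then there are cylinders $\Sigma=\Sigma_0,\dots,\Sigma_N$, with $\Sigma_N$ flat, such that for each $j<N$ some lift of $\Sigma_j$ has the same ends as some lift of $\Sigma_{j+1}$.
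\end{enumerate}
\end{lemma}

\begin{proof}
For (i) it suffices to lift $\Sigma$ to $U_o(\CC)$. Local sections of the submersion give a lift over small disjoint discs around the points of $\Sigma^{-1}(Z)$. By pushing in from the ends of the cylinder, the complement of the open discs deformation retracts onto a graph containing their boundary circles. Over this complement we have a fiber bundle with path connected fibers. So the lift extends first to the graph and then to the whole complement.

For (ii), since $X(\CC)$ is simply connected, there is a smooth homotopy of cylinders $\Sigma_\theta$ with fixed endpoints from $\Sigma$ to a flat cylinder. We may take it to be transverse to the strata of $Z$. It then misses the strata of complex codimension at least $2$, and the preimage of $Z$ is a compact $1$-manifold. After composing with a small diffeomorphism of the source, the function $\theta$ has finitely many critical points on this $1$-manifold. Then (i) applies to every $\Sigma_\theta$. If $\mu$ lifts $\Sigma_\theta$ and $\theta'$ is near $\theta$, then $\Lambda(\mu,\Sigma_{\theta'},o)$ is a lift of $\Sigma_{\theta'}$ with the same ends as $\mu$. We conclude by compactness of $[0,1]$.
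\end{proof}

\begin{lemma}\label{lem:Brauer}
Let $x_1,y_1,\dots,x_r,y_r\in X(\R)\setminus Z$, and suppose that $\sum_i(y_i-x_i)$ is orthogonal to $\Br(X_\R)$. Then there are real cylinders $\Sigma^i$ from $x_i$ to $y_i$, transverse to the strata of $Z$, with $\sum_i[\Sigma^i]=0$.
\end{lemma}

\begin{proof}
Choose a path from $x_i$ to $y_i$. By simple connectivity it is homotopic to its conjugate. The homotopy defines $\Sigma^i$ on half of the cylinder, and symmetry defines it on the other half. Since $z\mapsto-z$ is a free involution, we can make $\Sigma^i$ smooth and transverse equivariantly.

The same involution preserves orientation, so $\sigma_*[\Sigma^i]=[\Sigma^i]$. Modifying $\Sigma^i$ on a small disc and on its image changes $[\Sigma^i]$ by any prescribed element of $(1+\sigma_*)H_2$. So it is enough to show that $\sum_i\phi([\Sigma^i])=0$ for every homomorphism $\phi\colon H_2\to\Q/\Z$ that vanishes on $(1+\sigma_*)H_2$. Note that each $\phi([\Sigma^i])$ is then $0$ or $\frac12$.

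Let $\Gamma=\langle\sigma\rangle$. Such a $\phi$ is a $\Gamma$-invariant element of $H^2(X(\CC),\Q/\Z(1))$. Since $X(\CC)$ is simply connected and has a fixed point, the Hochschild--Serre spectral sequence shows that $\phi$ lifts to
\[
 \beta\in H^2_\Gamma(X(\CC),\Q/\Z(1))=H^2_{\textup{\'et}}(X_\R,\Q/\Z(1)).
\]
The class $\beta$ gives an element of $\Br(X_\R)$, with the same values at real points in $H^2(\Gamma,\Q/\Z(1))=\Br(\R)$.

Pull $\beta-\beta(x_i)$ back to the sphere defined by $\Sigma^i$, on which $\Gamma$ acts by a half turn fixing the two poles. The pullback vanishes at the first pole. By the Thom isomorphism, the classes with this property form the group $H^0(\Gamma,\Q/\Z(1))=\frac12\Z/\Z$, and ours corresponds to $\phi([\Sigma^i])$. Restriction to the second pole is cup product with the Euler class of the half turn, which is the generator of $H^2(\Gamma,\Z)$. By periodicity this is an isomorphism onto $H^2(\Gamma,\Q/\Z(1))=\frac12\Z/\Z$. Hence $\phi([\Sigma^i])=\beta(y_i)-\beta(x_i)$, and the sum over $i$ vanishes by hypothesis.
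\end{proof}

\begin{prop}\label{prop:paths}
Let $x_i,y_i\in X(\R)$, for $i\in\Z/r\Z$, and suppose that $\sum_i(y_i-x_i)$ is orthogonal to $\Br(X_\R)$. Then there are paths $\lambda_i\colon[0,1]\to W(\R)$ such that:
\begin{enumerate}[(i)]
 \item\label{it:p1} $u\circ\lambda_i$ is negative on $(0,1)$ and vanishes at $0$ and $1$;
 \item\label{it:p2} $\lambda_i(0)$ and $\lambda_i(1)$ send the node to the components of $X(\R)$ containing $x_i$ and $y_i$, respectively;
 \item\label{it:p3} $\lambda_i(1)$ and $\lambda_{i+1}(0)$ lie on the same irreducible component of $(W_0)_\CC$.
\end{enumerate}
\end{prop}

\begin{proof}
Moving the points within their components, we may assume that they lie outside $Z$. Take cylinders $\Sigma^1,\dots,\Sigma^r$ as in Lemma~\ref{lem:Brauer}. Concatenate them, inserting a flat cylinder from $y_i$ to $x_{i+1}$ for $1\leq i<r$. The result is a cylinder $\Sigma$ from $x_1$ to $y_r$ with $[\Sigma]=0$. Choose a lift $\tilde\mu$ of $\Sigma$, and let $\mu^i$ be its restriction to $\Sigma^i$. Since $\Sigma^i$ is real, $\nu^i(t,z):=\overline{\mu^i(t,-z)}$ is a second lift of $\Sigma^i$.

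We will only use the following finitely many lifts: $\tilde\mu$ and its restrictions to the pieces of $\Sigma$; the $\nu^i$; the lifts given by Lemma~\ref{lem:lifts}(ii) for $\Sigma$; and a lift independent of $z$ for each flat cylinder that has appeared.

\smallskip\noindent\emph{Step 1: a pair of lifts gives a path of conics.}
Let $\mu$ and $\nu$ be two of these lifts, possibly equal, of the same cylinder $\Sigma'$. Let $p_t$, $m_t$ and $m_t'$ be the $n$th Fej\'er means of the loops
\[
 z\mapsto s(\Sigma'(t,z)),\qquad z\mapsto\mu(t,z),\qquad w\mapsto\nu(t,-1/w).
\]
Regard $p_t$ as a polynomial in $z$ and $w$ by replacing $z^{-j}$ with $(-w)^j$ for $j>0$. The Fej\'er means converge uniformly in $t$. So if we take $n$ large, and then $\rho$ close to $1$, each $(-1,p_t,m_t,m_t')$ is a datum. Whenever $p_t$ is constant, in particular for $t=0$ and $t=1$, it remains a datum when $-1$ is replaced by any $u\in[-1,0]$. We obtain a path of data
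\begin{equation}\label{eq:path}
 (0,p_0,m_0,m_0')\rightsquigarrow(-1,p_0,m_0,m_0')\rightsquigarrow(-1,p_1,m_1,m_1')\rightsquigarrow(0,p_1,m_1,m_1').
\end{equation}
If $\mu=\nu$ is independent of $z$, we also have the path $(0,p_t,m_t,m_t')$. Choose one $n$ and one $\rho$ for all pairs, and apply Lemma~\ref{lem:gluing} to the union of these paths.

For the pair $(\mu^i,\nu^i)$ the data~\eqref{eq:path} are real. They give a path $\lambda_i'$ in $W(\R)$ that satisfies~\eqref{it:p1} and~\eqref{it:p2}.

\smallskip\noindent\emph{Step 2: comparing types.}
At each end of~\eqref{eq:path} we have a tree with two components. For $j=0,1$, let $A_j(\mu)$ and $A_j'(\nu)$ be the types of its $z$-line and its $w$-line. By Lemma~\ref{lem:gluing}(ii), they depend only on the loops $\mu(j,\cdot)$ and $\nu(j,\cdot)$, respectively. The two trees are joined by a path of trees, so they have the same type. Lemma~\ref{lem:types}\eqref{it:tree} gives
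\[
 A_0(\mu)^\sharp+A_0'(\nu)^\sharp=A_1(\mu)^\sharp+A_1'(\nu)^\sharp.
\]
Put $\Delta(\mu)=A_1(\mu)^\sharp-A_0(\mu)^\sharp$ in the group completion of $\calS$. Comparing the pairs $(\mu,\nu)$ and $(\nu,\nu)$, we find that $\Delta(\mu)=\Delta(\nu)$. So $\Delta$ takes the same value on lifts of the same cylinder. It also takes the same value on lifts with the same ends.

If $\mu$ is independent of $z$, then the path $(0,p_t,m_t,m_t')$ shows that $\Delta(\mu)=0$. Hence $\Delta$ vanishes on our lifts of flat cylinders, and the chain in Lemma~\ref{lem:lifts}(ii) gives $\Delta(\tilde\mu)=0$. It follows that $A_1(\mu^i)^\sharp$ and $A_0(\mu^{i+1})^\sharp$ agree in the group completion: for $i<r$ we use the flat piece between $\Sigma^i$ and $\Sigma^{i+1}$, and for $i=r$ we use $\tilde\mu$. By Lemma~\ref{lem:types}\eqref{it:semi}, there is a single $T\in\calS$ such that
\[
 E_i:=A_1(\mu^i)+T^\sharp=A_0(\mu^{i+1})+T^\sharp\qquad\text{for all }i\in\Z/r\Z,
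\]
and each $E_i$ is good.

\smallskip\noindent\emph{Step 3: attaching a curve of type $T^\sharp$.}
Choose $\tau\in T^\sharp$ passing through $o$. To every conic in the path $\lambda_i'$, attach $\tau$ at $z=\infty$ and its conjugate at $w=\infty$.

To smooth the two new nodes, blow up $\calC\times\A^2$ along $\{z=\infty,\ \varepsilon=0\}$ and $\{w=\infty,\ \varepsilon'=0\}$, where $\A^2$ has the real structure $(\varepsilon,\varepsilon')\mapsto(\bar\varepsilon',\bar\varepsilon)$. This is a flat family of curves over $\A^1\times\A^2$, whose fiber is $C_u$ when $\varepsilon\varepsilon'\neq0$. Our trees form a compact path of real points, lying over $\varepsilon=\varepsilon'=0$, in the scheme of maps from its fibers to $X$. That scheme is smooth over $\A^1\times\A^2$ along the path. So we can push the path to a small nonzero real value of $\varepsilon=\varepsilon'$ without changing $u$.

The result is a path $\lambda_i$ in $W(\R)$ that still satisfies~\eqref{it:p1} and~\eqref{it:p2}. The $z$-lines of $\lambda_i(1)$ and $\lambda_{i+1}(0)$ have type $E_i$, so their $w$-lines have the conjugate type $\bar E_i$. Both points therefore lie in $E_i\times_X\bar E_i\subset(W_0)_\CC$, which is irreducible because $E_i$ is good.
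\end{proof}

\subsection{A pencil over $k$}\label{sec:global}

We next pass from the paths to a curve over $k$, and from there to $\PP^1$ by restriction of scalars. For related reductions of fibrations over curves, see~\cite{Wittenberg, HW16}.

\begin{prop}\label{prop:pencil}
In Proposition~\ref{prop:paths}, suppose that the $2r$ points lie on distinct components of $X(\R)$. Then there are a smooth projective geometrically integral $k$-variety $Y$, a correspondence $\Psi$ from $Y$ to $X$ over $k$, and points $\eta_0,\eta_1\in Y(\R)$ such that:
\begin{enumerate}[(i)]
 \item\label{it:y1} there is a morphism $Y\to\PP^1$ whose generic fiber is a Weil restriction of a smooth conic;
 \item\label{it:y2} $\Psi_*(\eta_1-\eta_0)=\sum_i(y_i-x_i)$ in $A_0(X_\R)$;
 \item\label{it:y3} every element of $\Br(Y)$ takes the same value at $\eta_0$ and $\eta_1$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: a curve.}
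By Proposition~\ref{prop:paths}\eqref{it:p3}, all the paths lie on one irreducible component of $W$. Its dimension $d$ is at least $4$, because of the parameter $u$ and the automorphisms of $C_u$. The real points of a quasi-projective $k$-variety lie in an affine open subset, namely the locus where a suitable sum of squares does not vanish. So we may replace $W$ by an irreducible affine open subset containing the paths.

The $2r$ endpoints are distinct. We may therefore replace the $\lambda_i$ by disjoint smooth embedded arcs with the same endpoints, transverse to $W_0$. Prolong them slightly at both ends and reparameterize. This gives arcs $\lambda_i\colon[-3,3]\to W(\R)$ such that $u\circ\lambda_i$ is negative on $(0,1)$, positive outside $[0,1]$, and has simple zeros at $0$ and $1$. We call $\lambda_i(0)$ and $\lambda_i(1)$ the \emph{crossings}. Each irreducible component of the $k$-variety $W_0$ contains an even number of crossings.

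Choose a smooth map $W(\R)\to\R^{d-1}$ that vanishes on the arcs and is a submersion along them. Approximate it near the arcs, in the $C^1$ topology, by a $k$-morphism $\varphi\colon W\to\A^{d-1}$. For $a$ near $0$, the fiber $\varphi^{-1}(a)$ contains arcs that are close to the $\lambda_i$ and have all the same properties. If a component $D$ of $W_0$ contains a crossing, then $\varphi|_D$ is \'etale there, and so is dominant and generically finite. Hilbert subsets of $k^{d-1}$ are dense in $\R^{d-1}$. So we can choose $a\in k^{d-1}$ near $0$ such that $D\cap\varphi^{-1}(a)$ is a single closed point $Q_D$ for each such $D$. Replace the $\lambda_i$ by the nearby arcs in $\varphi^{-1}(a)$.

The fiber is smooth along the arcs, and consecutive arcs meet a common $Q_D$. Hence all the arcs lie on one irreducible $k$-curve. Let $B$ be its smooth projective model.

\smallskip\noindent\emph{Step 2: the pencil.}
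Consider a smooth function on $B(\R)$ that is positive off the arcs and takes the value $(\theta+2)(\theta-\frac32)+\epsilon_i$ at $\lambda_i(\theta)$, where the $\epsilon_i$ are small and distinct. Approximate it in the $C^2$ topology by a function $g\in k(B)$ without real poles. For real numbers $t_0$ near $-4$ and $t_1$ near $0$, we then have the following.
\begin{itemize}
 \item The fiber $g^{-1}(t_0)$ has no real points.
 \item Every real point with $g\leq t_1$ lies on one of the arcs. Each arc has exactly two points with $g=t_1$, one with $\theta<0$ and one with $\theta>1$.
 \item The map $g$ is \'etale along each $\lambda_i([0,1])$, and its values at the crossings are distinct and lie in $(t_0,t_1)$.
\end{itemize}
Let $V\subset\A^1_k$ be a dense open set over which $g$ is \'etale and for which $g^{-1}(V)$ maps to $W\setminus W_0$. Let $Y_V\to V$ be the Weil restriction along $g$ of the pullback of $\calC$ to $g^{-1}(V)$. Let $Y\to\PP^1$ be a smooth projective compactification. Then~\eqref{it:y1} holds.

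A point of $Y_V$ above $t$ consists of one point on the conic over each point of $g^{-1}(t)$. Summing their images in $X$, and taking the closure in $Y\times X$, defines the correspondence $\Psi$. Choose $t_0,t_1\in V(\R)$. The function $u$ is positive at all real points of $B$ above $t_0$ and $t_1$, so there are points $\eta_j\in Y(\R)$ above $t_j$.

The real points of the conics over $\lambda_i([-3,0])$ form a connected set, so they map to the component of $x_i$. Likewise, those over $\lambda_i([1,3])$ map to the component of $y_i$. Thus $\Psi_*\eta_0$ is a norm from $\CC$, and $\Psi_*\eta_1$ is congruent to $\sum_i(x_i+y_i)$ modulo norms. Now~\eqref{it:y2} follows from~\eqref{it:a} and~\eqref{it:b}.

\smallskip\noindent\emph{Step 3: the Brauer group.}
Let $\beta\in\Br(Y)$. The geometric generic fiber of $Y\to\PP^1$ is a product of projective lines, so its Brauer group is trivial and its Picard group is a permutation module. Hence $\beta$ is the pullback of some $\gamma\in\Br(k(t))$. Over $k(\sqrt{-1})$ the point $z=\infty$ gives a section of $Y\to\PP^1$, so $\gamma$ becomes unramified over this field. Each residue of $\gamma$ is therefore trivial or equal to the class of $-1$. By Faddeev's exact sequence,
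\[
 \gamma=\gamma_0+(-1,\Phi(t))
\]
for some $\gamma_0\in\Br(k)$ and some squarefree $\Phi\in k[t]$. The fibers over $V$ are geometrically integral, so we may take $\Phi$ to have no zeros on $V$. To prove~\eqref{it:y3}, we must show that $\Phi$ has an even number of real roots in $(t_0,t_1)$.

Let $c\in(t_0,t_1)$ be different from the values of $g$ at the crossings. Consider the conic over the completion of $B_\R$ at a point above $c$. It is split if the point is not real, or if $u>0$ there. Otherwise $u<0$ and $g$ is \'etale at the point, and we get the constant conic $C_{-1}$ over $\R((t-c))$. So over $\R((t-c))$ the variety $Y$ is birational to the product of a projective space and a power of $C_{-1}$. The $(t-c)$-adic valuation therefore extends to $\R(Y)$ with ramification index $1$ and with $-1$ a nonsquare in the residue field. Since $\beta$ is unramified, $\Phi(c)\neq0$.

So every root of $\Phi$ in $(t_0,t_1)$ is the value of $g$ at a crossing. The crossings on a given component $D$ are real points of the same closed point $Q_D$, so the corresponding values of $g$ are conjugate over $k$. Either all of them are roots of $\Phi$ or none is. They are distinct and even in number, which proves~\eqref{it:y3}.
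\end{proof}

\subsection{The proof of Theorem~\ref{thm:Intro}}

We use the following case of the fibration theorem for $0$-cycles.

\begin{thm}[{Harpaz and Wittenberg~\cite[Corollary 8.5]{HW16}}]\label{thm:HW}
Let $Y$ be a smooth projective geometrically integral variety over a number field $k$. Suppose that $Y$ has a morphism to $\PP^1$ whose generic fiber is a homogeneous space of a connected linear group with connected geometric stabilizers. Let $(\zeta_{v'})\in\prod_{v'}\CH_0(Y_{k_{v'}})$ be orthogonal to $\Br(Y)$, and let $n\geq1$. Then there is a class $\zeta\in\CH_0(Y)$ that is congruent to $\zeta_{v'}$ modulo $n$ at each finite place $v'$, and modulo $n$ and norms from $\CC$ at each archimedean place $v'$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:Intro}]
We may assume that $\xi_v\neq0$. By~\eqref{it:a} and~\eqref{it:b}, we can write $\xi_v=\sum_i(y_i-x_i)$ with the points on distinct components of $X(\R)$. Set $\xi_{v'}=0$ for $v'\neq v$.

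Take $Y$, $\Psi$, $\eta_0$ and $\eta_1$ as in Proposition~\ref{prop:pencil}. The generic fiber of $Y\to\PP^1$ is homogeneous under a Weil restriction of a form of $\mathrm{PGL}_2$, and its geometric stabilizers are Borel subgroups. By Proposition~\ref{prop:pencil}\eqref{it:y3}, the family that equals $\eta_1-\eta_0$ at $v$ and $0$ elsewhere is orthogonal to $\Br(Y)$.

Let $N$ be an even integer that annihilates all the groups $A_0(X_K)$, and let $P$ be a closed point of $X$, of degree $e$. Apply Theorem~\ref{thm:HW} with $n=Ne$ to obtain $\zeta\in\CH_0(Y)$. Looking at a finite place, we see that $\Psi_*\zeta$ has degree $Nec$ for some integer $c$. Put
\[
 \xi=\Psi_*\zeta-NcP\in A_0(X).
\]
At a finite place, $\xi$ is $N$ times a class of degree $0$, and so it vanishes. At an archimedean place $v'$, the class $\xi-\xi_{v'}$ is a norm from $\CC$, because $N$ is even. It has degree $0$ and $A_0(X_\CC)=0$, so it vanishes as well.
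\end{proof}

\section{Complements}\label{sec:complements}

\subsection{Fano complete intersections}

\begin{cor}\label{cor:CI}
Let $X$ be a smooth projective rationally connected variety over a number field $k$, and suppose that $\Br(k_v)\to\Br(X_{k_v})$ is surjective for every real place $v$. Then the image of $A_0(X)$ in $\bigoplus_vA_0(X_{k_v})$ contains $\bigoplus_{v\mid\infty}A_0(X_{k_v})$. In particular, this holds for every smooth Fano complete intersection of dimension at least $3$.
\end{cor}

\begin{proof}
Constant Brauer classes are orthogonal to cycles of degree $0$, so Theorem~\ref{thm:Intro} applies to every class at every real place. Smooth Fano varieties are rationally connected~\cite[V.2]{Kol96}. By the Lefschetz theorems, a smooth complete intersection of dimension at least $3$ has geometric Picard group $\Z$ and trivial geometric Brauer group. So its Brauer group over $k_v$ consists of constant classes.
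\end{proof}

\begin{rmk}
Consider the smooth quartic threefold $X\subset\PP^4_\Q$ defined by
\[
 2\sum_{j=1}^4(X_j^2-X_0^2)^2=X_0^4.
\]
Its real locus consists of $16$ spheres, one around each point $(1:\pm1:\pm1:\pm1:\pm1)$. Given any even number of these spheres, Corollary~\ref{cor:CI} yields a $0$-cycle of degree $0$ over $\Q$ that has an odd number of real points on exactly those spheres and is rationally trivial over every $\Q_p$. Thus $A_0(X)$ has at least $2^{15}$ elements that vanish at all finite places.
\end{rmk}

\subsection{Comparison with the full conjecture}

For the varieties in Corollary~\ref{cor:CI}, the exactness of~\eqref{eq:E} is reduced to families supported at the finite places. In particular, it holds whenever $A_0(X_{k_v})=0$ for all finite $v$. We do not prove that nonzero classes at finite places can be approximated. Nor do we obtain rational points, or a Hasse principle for $0$-cycles of degree $1$.

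For a general $X$, the conjecture predicts the conclusion of Theorem~\ref{thm:Intro} as soon as $\xi_v$ is orthogonal to $\Br(X)$. This can be weaker than orthogonality to $\Br(X_{k_v})$, and we do not treat the difference. The stronger hypothesis enters only through Lemma~\ref{lem:Brauer}. It allows us to pair the crossings on irreducible components of $W_0$, so that their contributions to each class in $\Br(Y)$ cancel.

\begin{thebibliography}{CTSD94}

\bibitem[CT95]{CT95} J.-L. Colliot-Th\'el\`ene, \emph{L'arithm\'etique du groupe de Chow des z\'ero-cycles}, J. Th\'eor. Nombres Bordeaux \textbf{7} (1995).

\bibitem[CT05]{CT05} J.-L. Colliot-Th\'el\`ene, \emph{Un th\'eor\`eme de finitude pour le groupe de Chow des z\'ero-cycles d'un groupe alg\'ebrique lin\'eaire sur un corps $p$-adique}, Invent. Math. \textbf{159} (2005).

\bibitem[CTI81]{CTI} J.-L. Colliot-Th\'el\`ene and F. Ischebeck, \emph{L'\'equivalence rationnelle sur les cycles de dimension z\'ero des vari\'et\'es alg\'ebriques r\'eelles}, C. R. Acad. Sci. Paris \textbf{292} (1981).

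\bibitem[CTS81]{CTS} J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc, \emph{On the Chow groups of certain rational surfaces: a sequel to a paper of S. Bloch}, Duke Math. J. \textbf{48} (1981).

\bibitem[CTSD94]{CTSD} J.-L. Colliot-Th\'el\`ene and P. Swinnerton-Dyer, \emph{Hasse principle and weak approximation for pencils of Severi--Brauer and similar varieties}, J. reine angew. Math. \textbf{453} (1994).

\bibitem[Deb01]{Debarre} O. Debarre, \emph{Higher-dimensional algebraic geometry}, Springer, 2001.

\bibitem[Don93]{Donaldson} S. K. Donaldson, \emph{The approximation of instantons}, Geom. Funct. Anal. \textbf{3} (1993).

\bibitem[For17]{Forstneric} F. Forstneri\v{c}, \emph{Stein manifolds and holomorphic mappings}, 2nd ed., Springer, 2017.

\bibitem[FP97]{FP} W. Fulton and R. Pandharipande, \emph{Notes on stable maps and quantum cohomology}, Algebraic geometry (Santa Cruz 1995), Amer. Math. Soc., 1997.

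\bibitem[Gou12]{Gournay} A. Gournay, \emph{A Runge approximation theorem for pseudo-holomorphic maps}, Geom. Funct. Anal. \textbf{22} (2012).

\bibitem[HW16]{HW16} Y. Harpaz and O. Wittenberg, \emph{On the fibration method for zero-cycles and rational points}, Ann. of Math. \textbf{183} (2016).

\bibitem[HW20]{HW20} Y. Harpaz and O. Wittenberg, \emph{Z\'ero-cycles sur les espaces homog\`enes et probl\`eme de Galois inverse}, J. Amer. Math. Soc. \textbf{33} (2020).

\bibitem[Jou73]{Jouanolou} J.-P. Jouanolou, \emph{Une suite exacte de Mayer--Vietoris en $K$-th\'eorie alg\'ebrique}, Lecture Notes in Math. \textbf{341}, Springer, 1973.

\bibitem[KS86]{KS} K. Kato and S. Saito, \emph{Global class field theory of arithmetic schemes}, Contemp. Math. \textbf{55}, Amer. Math. Soc., 1986.

\bibitem[Kol96]{Kol96} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[Kol04]{Kol04} J. Koll\'ar, \emph{Specialization of zero cycles}, Publ. Res. Inst. Math. Sci. \textbf{40} (2004).

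\bibitem[KSz03]{KSz} J. Koll\'ar and E. Szab\'o, \emph{Rationally connected varieties over finite fields}, Duke Math. J. \textbf{120} (2003).

\bibitem[Lia13]{Liang} Y. Liang, \emph{Arithmetic of $0$-cycles on varieties defined over number fields}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{46} (2013).

\bibitem[Sal88]{Sal} P. Salberger, \emph{Zero-cycles on rational surfaces over number fields}, Invent. Math. \textbf{91} (1988).

\bibitem[Ski97]{Skinner} C. M. Skinner, \emph{Forms over number fields and weak approximation}, Compositio Math. \textbf{106} (1997).

\bibitem[TX26]{TX} Z. Tian and Z. Xu, \emph{Integral Tate conjecture for one-cycles and local-global principle for rationally connected varieties}, arXiv:2612.03876.

\bibitem[Ver76]{Verdier} J.-L. Verdier, \emph{Stratifications de Whitney et th\'eor\`eme de Bertini--Sard}, Invent. Math. \textbf{36} (1976).

\bibitem[Wei26]{Wei} D. Wei, \emph{Intersections of two quadrics in $\mathbf P^5$ and $\mathbf P^6$}, arXiv:2612.12782.

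\bibitem[Wit12]{Wittenberg} O. Wittenberg, \emph{Z\'ero-cycles sur les fibrations au-dessus d'une courbe de genre quelconque}, Duke Math. J. \textbf{161} (2012).

\bibitem[Wu26]{Wu} P. Wu, \emph{Approximation of sections over real curves}, arXiv:2611.41331.

\end{thebibliography}

\end{document}
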